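# Width Hierarchies of Multilinear and Homogeneous Algebraic Branching Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the theorem of Ben-Or and Cleve, algebraic branching programs (ABPs) of width 3 are as powerful as formulas. Dörfler and Rogovskyy recently showed that *monotone* ABPs form a strict width hierarchy instead. We prove that such hierarchies persist in the presence of cancellations. Over every field, each additional unit of width increases the power of syntactically multilinear ABPs, and likewise of homogeneous ABPs.

In the multilinear case the separation is exponential and tight. For fixed $3\le w<k$, an explicit polynomial with a multilinear ABP of width $k$ and size $O(n)$ has complexity $2^{\Theta(n^{1/\lfloor (w-1)/2\rfloor})}$ at width $w$. In both models, bounded width is strictly weaker than formulas, so the Ben-Or–Cleve theorem has neither a multilinear nor a homogeneous version.

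Finally, we show that for general ABPs of polylogarithmic formal degree, bounded width has exactly the power of bounded depth.

## 1 Introduction

The width of an ABP is the number of intermediate results that it keeps at one time. Width 2 cannot compute some quadratic polynomials at all [AW16], while width 3 already simulates formulas with polynomial overhead [BC92]. Up to polynomial factors, all constant widths from 3 on therefore have the same power.

Monotone computation behaves differently. Arvind, Joglekar and Srinivasan [AJS09] obtained an infinite width hierarchy for monotone circuits. Dörfler and Rogovskyy [DR26] separated every two consecutive widths of monotone ABPs. For fixed $3\le w<k$, they showed that a product of $n$ matrices of dimension $k$ needs size $2^{\Omega(n^{1/(w-2)})}$ at width $w$. Komarath and Narayanan [KN26] then determined the monotone bounded-width complexity of coloured isomorphism polynomials. All of these proofs count monomials, so they do not apply once monomials can cancel.

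The simulation of [BC92] uses cancellations, but it also gives up two properties that monotone computations have automatically. It is not multilinear on multilinear formulas, and it is not homogeneous on homogeneous formulas. Is this necessary?

The multilinear question goes back to the study of bounded width by Mahajan and Rao [MR08] and by Jansen, Mahajan and Rao [JMR13]. The latter showed that syntactically multilinear circuits of constant width can be simulated by multilinear ABPs of constant width, and these in turn by multilinear formulas. To our knowledge, the converse of the last step has remained open. The known lower bounds do not settle it. Those of [Raz09, DMPY12] hold for formulas too. The bound of [CLS19] for small-depth formulas concerns a polynomial that has width 2. The exponential bounds of [RR18] concern special classes such as sums of read-once oblivious ABPs.

In the homogeneous setting, [DGIJL24] gives a variant of the simulation with homogeneous linear inputs. Its intermediate results remain inhomogeneous.

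### 1.1 Our Contributions

All results hold over every field. We write $\mathsf{mlVBP}_w$ and $\mathsf{hVBP}_w$ for the families with polynomial-size multilinear and homogeneous ABPs of width $w$. The corresponding formula classes are $\mathsf{mlVF}$ and $\mathsf{hVF}$.

**A Hierarchy of Multilinear ABPs.** We prove
$$\mathsf{mlVBP}_1\subsetneq \mathsf{mlVBP}_2\subsetneq \mathsf{mlVBP}_3\subsetneq\cdots .$$
The separating polynomial is a projection of iterated matrix multiplication, and we determine its complexity at each smaller width up to a constant factor in the exponent (Theorem 4.1). For iterated matrix multiplication itself, we get the same bound against set-multilinear ABPs, which include monotone ones (Corollary 5.2). The constant-width hierarchy of [DR26] is thus a special case.

**A Hierarchy of Homogeneous ABPs.** We prove $\mathsf{hVBP}_w\subsetneq\mathsf{hVBP}_{w+1}$ for every $w\ge1$ (Theorem 6.7).

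**No Multilinear or Homogeneous Ben-Or–Cleve Theorem.** A single family in $\mathsf{mlVF}$ requires multilinear ABPs of size $2^{N^{\Omega(1)}}$ at every constant width (Corollary 5.3). A single family in $\mathsf{hVF}$ requires homogeneous ABPs of superpolynomial size at every constant width (Corollary 6.4).

**Bounded Width and Bounded Depth.** At polynomial size and polylogarithmic formal degree, bounded-width ABPs and bounded-depth formulas compute the same families (Theorem 6.2). So every efficient bounded-width simulation of formulas must sometimes raise the formal degree from $\log\log N$ to more than polylogarithmic.

Our results concern fixed widths. We do not extend the separations for growing width in [DR26].

## 2 Preliminaries

### 2.1 Algebraic Branching Programs

An *ABP* $A$ over a field $\mathbb F$ is a layered directed graph whose edges are labeled by affine forms. Its first layer is $\{s\}$ and its last layer is $\{t\}$. We write $f_{u\to v}$ for the sum, over all $u$–$v$ paths, of the product of their labels. The ABP computes $f_{s\to t}$. We always discard edges labeled $0$ and nodes on no $s$–$t$ path.

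The *size* $|A|$ is the number of nodes, the *length* is the number of edges on an $s$–$t$ path, and the *width* is the size of the largest layer. The *inner width* is the size of the largest layer other than the first and last. It is $0$ for a single edge. The *formal degree* is the maximum number of non-constant labels on a path.

An ABP is (syntactically) *multilinear* if no variable occurs in two labels on the same path. Different paths may read the variables in different orders.

An ABP is *homogeneous* if every $f_{s\to v}$ is homogeneous. Constant labels are allowed, as in [DR26], so width 3 computes every homogeneous polynomial. Put $\deg v=\deg f_{s\to v}$. Delete the nodes computing $0$, and replace the label of each edge $(u,v)$ by its homogeneous part of degree $\deg v-\deg u$. This changes no remaining $f_{s\to v}$, and we assume it has been done. The formal degree then equals the degree of the output.

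We write $\operatorname{imm}_{k,n}=(X^{(1)}\cdots X^{(n)})_{1,1}$, where the $X^{(i)}$ are $k\times k$ matrices of distinct variables. Logarithms written $\log$ have base 2.

### 2.2 Algebraic Formulas

Formulas have unbounded fan-in. A formula is multilinear if the factors of each product use disjoint variables, and homogeneous if each gate computes a homogeneous polynomial. Its formal degree is computed like the degree, ignoring cancellations. Its *product depth* is the maximum number of product gates on a path.

**Lemma 2.1.**

1. A product of ABPs of width $w$ has an ABP of width $w$.
2. A sum of ABPs of width $w$ has an ABP of width $w+2$. For two summands, width $w+1$ suffices.
3. Let $k\ge2$, $\Delta\ge1$ and $\mu=\lceil n^{1/\Delta}\rceil$. Then $\operatorname{imm}_{k,n}$ has a formula with $\Delta$ levels of sums alternating with $\Delta$ levels of products, with a sum at the root. Sums have fan-in at most $k^{\mu-1}$. Products have at most $\mu$ factors, which involve disjoint ranges of matrices. Repeated halving gives a formula of the same kind with at most $(2k)^{\lceil\log n\rceil}$ leaves.

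These are the constructions of [DR26, Lemmas 5.1, 5.2 and 5.4], which work over any field. For two summands, run the first while carrying the constant $1$, and then the second while carrying the first result.

In parts 1 and 2 the lengths add. Multilinearity is preserved if factors use disjoint variables, and homogeneity is preserved if summands have equal degree. Hence a formula with $\Delta$ levels of sums gives an ABP of width $2\Delta+1$ and the same formal degree. Conversely, repeated halving turns a bounded-width ABP into a polynomial-size formula and preserves both properties.

## 3 Proof Overview

For multilinear ABPs we use the rank of a coefficient matrix. Each variable $x_i$ receives a real *imbalance* $\omega_i$. A factor on a variable set $S$ loses a factor $e^{-|\omega(S)|/2}$ of its possible rank, where $\omega(S)=\sum_{i\in S}\omega_i$. We choose the imbalances at random so that their prefix sums stay in a range of length $2\ln k$. Width $k$ then suffices for nearly full rank.

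Now cut a narrower ABP at several layers. Each cut increases the rank by a factor of at most $k-1$. Each step between cuts with imbalance $2\ln k$ decreases it by a factor of $k$. So a long run of such steps loses rank.

This framework follows the partial derivative method [NW97, Raz09], its use with random walks [DMPY12, CLS19, TLS22], and the relative rank of [LST21]. There are two obstacles to applying it here.

First, in Raz's matrix all imbalances are multiples of $\ln2$, which is too coarse to distinguish $k$ from $k-1$. We replace the variables by Kronecker's singular pencils, in the spirit of Koszul flattenings [LO15]. This gives imbalances $\pm\ln\frac{j+1}{j}$.

Second, nodes in one layer may have read unrelated sets of variables, and a single step may read most of them. We remove two disjoint paths from the ABP. Either a computation reads many variables while avoiding both paths, and we recurse with width $w-2$, or it proceeds in many small steps. The Chain Lemma shows that small steps lose rank in any variable order.

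For homogeneous ABPs, we first reduce bounded width to bounded depth. We then show that equality of two consecutive widths would let one fixed width simulate formulas of every constant depth. This contradicts the lower bounds of [LST21, For24].

## 4 The Multilinear Separation

Let $J$ be the $k\times k$ matrix with ones on the superdiagonal and zeros elsewhere. Let $Y_0,\dots,Y_n$ be $k\times k$ matrices of distinct variables. Define
$$H_{k,n}=\big(Y_0(I+x_1J)\,Y_1(I+x_2J)\cdots(I+x_nJ)\,Y_n\big)_{1,1}.$$
This expression is a multilinear ABP of width $k$ and length $2n+1$.

**Theorem 4.1.** Fix $1\le w<k$. If $w\ge3$ and $\Delta=\lfloor (w-1)/2\rfloor$, then the smallest multilinear ABP of width $w$ for $H_{k,n}$ has size $2^{\Theta(n^{1/\Delta})}$. If $w\le2$, no such ABP exists for large $n$.

In this section, constants may depend on $k$. The letters $C\ge1$ and $c>0$ denote constants that may change between statements. We view all polynomials as polynomials in $x_1,\dots,x_n$ over $\mathbb K=\mathbb F(Y_0,\dots,Y_n)$, and we identify $x_i$ with its index $i$.

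### 4.1 A Rank Measure

A *flow* is a sequence of integers $p_0,\dots,p_n\in[-(k-1),k-1]$ with $|p_i-p_{i-1}|\le1$. Put
$$b_i=|p_i|+1,\qquad \omega_i=\operatorname{sgn}(p_i)\ln b_i-\operatorname{sgn}(p_{i-1})\ln b_{i-1}.$$
Let $U_j=[I_j\mid 0]$ and $U_j'=[0\mid I_j]$, both of size $j\times(j+1)$. With $j=\min(b_{i-1},b_i)$, assign to $x_i$ the pair of matrices
$$(E_i,F_i)=\begin{cases}((1),(0))&\text{if }\omega_i=0,\\ (U_j,U_j')&\text{if }\omega_i<0,\\ (U_j^{\top},U_j'^{\top})&\text{if }\omega_i>0.\end{cases}$$
In each case, the ratio of rows to columns is $e^{\omega_i}$.

Let $g$ be multilinear in the variables $S\subseteq[n]$. Define $M_S(g)$ linearly in $g$ by sending a monomial to the Kronecker product, over $i\in S$, of $F_i$ if $x_i$ occurs in the monomial and $E_i$ otherwise. The *relative rank* of $g$ is
$$\rho_S(g)=\frac{\operatorname{rank}M_S(g)}{\sqrt{\#\text{rows}\cdot\#\text{columns}}}.$$

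**Lemma 4.2.** For every flow:

1. $\rho_S(g)\le e^{-|\omega(S)|/2}\le1$.
2. $\rho_S(g+g')\le\rho_S(g)+\rho_S(g')$.
3. If $g$ and $g'$ are polynomials on disjoint sets $S$ and $S'$, then $\rho_{S\cup S'}(gg')=\rho_S(g)\rho_{S'}(g')$.

*Proof.* Rank is at most the smaller dimension, is subadditive, and is multiplicative under Kronecker products. ∎

**Lemma 4.3.** For every flow, $\rho_{[n]}(H_{k,n})\ge1/k$.

*Proof.* We first check that the square matrix $Q_j=U_j\otimes U_j^\top+U_j'\otimes U_j'^\top$ is invertible. It maps a $(j+1)\times j$ matrix $W$ to the matrix with entries
$$W_{a,b}+W_{a+1,b-1}\qquad(1\le a\le j,\ 1\le b\le j+1),$$
where $W$ is padded by zero columns $0$ and $j+1$. If the image is zero, the entries along each antidiagonal of the padded matrix agree up to sign. There are $j+1$ rows but only $j$ original columns, so every antidiagonal that meets $W$ contains a padded zero. Thus $W=0$.

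Define a $b_{i-1}\times b_i$ matrix $\Lambda_i=\Lambda_i^0+x_i\Lambda_i^1$ as follows:

- If $b_i>b_{i-1}$, it is $U_j+x_iU_j'$.
- If $b_i<b_{i-1}$, it is $U_j^\top+x_iU_j'^\top$.
- Otherwise it is the top left corner of $I+x_iJ$.

Each $\Lambda_i$ is a submatrix of $I+x_iJ$, possibly after reversing the order of rows and columns. Hence every entry of $\Lambda_1\cdots\Lambda_n$ arises from $H_{k,n}$ by substituting constants for the $Y$-variables. Such a substitution cannot increase the rank.

Consider $T_i=\Lambda_i^0\otimes E_i+\Lambda_i^1\otimes F_i$. It has indices $a_{i-1},a_i$ from $\Lambda_i$, as well as a row index $y_i$ and a column index $z_i$ from $E_i$. If $p_{i-1},p_i\ge0$, view it as a matrix with rows $(a_{i-1},y_i)$ and columns $(a_i,z_i)$. Otherwise $p_{i-1},p_i\le0$, and we use rows $(a_i,y_i)$ and columns $(a_{i-1},z_i)$. In all cases this matrix is an identity, $Q_j$ or $Q_j^\top$, so it is invertible.

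Now contract $T_1,\dots,T_n$ in order along the indices $a_1,\dots,a_{n-1}$. If $p_i\neq0$, then $a_i$ is a row index in one of $T_i,T_{i+1}$ and a column index in the other. If $p_i=0$, it takes only one value. Each contraction is therefore a product of two invertible matrices, each tensored with an identity.

The result is an invertible matrix consisting of $b_0b_n$ blocks. These blocks are the matrices $M_{[n]}(g)$ for the entries $g$ of $\Lambda_1\cdots\Lambda_n$. If they have size $R\times R'$, the whole matrix has order $\sqrt{b_0b_nRR'}$. So some block has relative rank at least $(b_0b_n)^{-1/2}\ge1/k$. ∎

### 4.2 Random Flows

Let $m=2k-1$ and assume $m\mid n$. Split $[n]$ into consecutive *blocks* $B_1,\dots,B_{n/m}$ of length $m$. For $0\le j\le n/m$, draw independent uniform *seeds*
$$\zeta_j=(\sigma_j,\xi_j)\in\{\pm1\}\times[m].$$
Set $p_{jm}=\sigma_j(k-1)$. If $\sigma_{j-1}=\sigma_j$, the flow is constant across $B_j$. Otherwise it moves monotonically between its two end values, pausing only at the $\xi_j$-th step. In that case we say that $B_j$ *flips*, and $\omega(B_j)=\pm2\ln k$.

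For $i\in B_j$, the pair $(E_i,F_i)$ depends only on $\zeta_{j-1}$ and $\zeta_j$. So each seed affects at most $q:=2m$ variables.

**Lemma 4.4.** Let $S_1,\dots,S_r$ be disjoint, and let $Z_l\in[0,1]$ be determined by $(E_i,F_i)_{i\in S_l}$. Then $\mathbb E\prod_lZ_l\le\prod_l(\mathbb EZ_l)^{1/q}$.

*Proof.* Finner's inequality [Fin92] concerns nonnegative functions $Z_l$ of independent random variables, each of which affects at most $q$ of the functions. It states that $\mathbb E\prod_l Z_l\le\prod_l(\mathbb EZ_l^q)^{1/q}$. Here $Z_l^q\le Z_l$. ∎

**Lemma 4.5.** There is a constant $\beta\ge1$ such that every affine form $g$ on $S$ satisfies $\mathbb E\rho_S(g)\le\beta e^{-|S|/\beta}$.

*Proof.* A monomial has relative rank at most $\prod_{i\in S}e^{-|\omega_i|/2}$. Each $\omega_i$ is nonzero with probability at least $1/3$, and then $|\omega_i|\ge\ln\frac{k}{k-1}$. By Lemma 4.4, the expectation for one monomial is at most $e^{-c|S|}$. There are at most $|S|+1$ monomials. ∎

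Call seed $j$ *relevant* for $S$ if $\omega(S)$, as a function of all seeds, depends on $\zeta_j$. Say that $S$ *splits* a block if it contains some but not all of it.

If $S$ splits $B_j$, then seed $j$ is relevant. Indeed, take two adjacent positions of $B_j$ of which exactly one is in $S$. Let $B_j$ flip, and move the pause from one position to the other. This changes $\omega(S)$.

**Lemma 4.6.** For every $\eta>0$ there is a constant $\nu$ with the following property. Let $\mathcal C$ be a set of seeds, and suppose that $S$ has at least $\nu$ relevant seeds whose indices are at distance at least 2 from $\mathcal C$. Then, conditioned on any values of the seeds in $\mathcal C$,
$$\Pr[\,|\omega(S)|<2\ln k\,]\le\eta.$$

*Proof.* Choose a set $\mathcal J$ of at least $\nu/3$ of these seeds, with pairwise distance at least 3. Seed $j$ enters $\omega(S)$ only through $G_j=\omega(S\cap(B_j\cup B_{j+1}))$, which is a function of $\zeta_{j-1},\zeta_j,\zeta_{j+1}$. At the two ends, we omit blocks and seeds that do not exist.

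Reveal all seeds outside $\mathcal J$. The neighbours of the seeds in $\mathcal J$ are distinct and lie outside $\mathcal C$. So independently for each $j\in\mathcal J$, with probability at least $(2m)^{-2}$, the function $G_j$ remains non-constant in $\zeta_j$.

Now $\omega(S)$ is a constant plus the sum of the independent variables $G_j$. Their distributions come from a finite list depending only on $k$. With probability tending to 1 as $\nu\to\infty$, one non-degenerate distribution occurs $\Omega(\nu)$ times. By the central limit theorem, the sum then lies in any given interval of length $4\ln k$ with probability $o(1)$. ∎

Fix a constant $r\ge1$ with $(k-1)^{r+1}\le k^r/2$.

**Lemma 4.7 (Window Lemma).** There are constants $\lambda\ge1$ and $\pi>0$ with the following property. Let $\mathcal S_1,\dots,\mathcal S_r$ be families of at most $k^2$ sets each. Suppose that, for each $l$, at least $\lambda$ variables lie in all members of $\mathcal S_l$ and in no member of another family. Then with probability at least $\pi$, every set $S$ in every family satisfies $|\omega(S)|\ge2\ln k$.

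*Proof.* There are at most $u=rk^2$ sets. Take $\nu$ from Lemma 4.6 for $\eta=1/(2u)$, and let $\lambda=m3^u\nu+1$.

Start with $\mathcal C=\emptyset$. Repeat the following as long as possible. Take a set, not yet declared *light*, with fewer than $\nu$ relevant seeds at distance at least 2 from $\mathcal C$. Declare it light, and add all its relevant seeds to $\mathcal C$. Each round increases $|\mathcal C|$ to at most $3|\mathcal C|+\nu$, so at the end $|\mathcal C|\le3^u\nu$.

At most $|\mathcal C|$ blocks are split by light sets, and they contain fewer than $\lambda$ variables. So for each $l$, one of the $\lambda$ given variables lies in a block $B_{j_l}$ that no light set splits. This block is contained in every light member of $\mathcal S_l$ and is disjoint from all other light sets.

Consider a flow that flips exactly in the blocks $B_{j_l}$ for which $\mathcal S_l$ has a light member. Every light set then has imbalance $\pm2\ln k$. This remains true whenever the seeds in $\mathcal C$ agree with this flow, which happens with probability $(2m)^{-|\mathcal C|}$.

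Conditioned on that event, Lemma 4.6 applies to every set that is not light. All of them have imbalance at least $2\ln k$ in absolute value with probability at least $1/2$. We may take $\pi=\frac12(2m)^{-3^u\nu}$. ∎

### 4.3 Computations with Small Steps

We need to contract parts of an ABP, so we allow more general labels. A *program* is a layered graph from $s$ to $t$ with a set $X_v\subseteq[n]$ at each node. Every edge $(u,v)$ satisfies $X_u\subseteq X_v$ and is labeled by a multilinear polynomial on $X_v\setminus X_u$.

A multilinear ABP is a program: let $X_v$ contain the $x$-variables that occur on some $s$–$v$ path.

The *gap* of an edge, path or program from $u$ to $v$ is $|X_v\setminus X_u|$. Relative ranks are always taken on this difference set, and $\rho(A)$ denotes the relative rank of the polynomial of $A$. A program is *narrow* if its inner width is less than $k$. To *contract* a program to some of its layers, keep only those layers and join connected nodes $u,v$ in consecutive ones by an edge labeled $f_{u\to v}$. Programs without an $s$–$t$ path have $\rho=0$, and we ignore them.

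Let $A'$ be a subprogram from $a$ to $b$. A *class through $A'$* consists of all concatenations of a prefix from some fixed set of $s$–$a$ paths, an arbitrary path of $A'$, and a suffix from some fixed set of $b$–$t$ paths. By Lemma 4.2,
$$\text{the polynomial of a class through }A'\text{ has relative rank at most }\rho(A').\tag{$*$}$$

We start with the case in which the variable sets are nested.

**Lemma 4.8.** Let $A$ be a narrow program with layers $V_0,\dots,V_T$, occurring in this order. Suppose there are sets $W_0\subseteq W_0'\subseteq W_1\subseteq\dots\subseteq W_T'$ such that $W_l\subseteq X_v\subseteq W_l'$ for all $v\in V_l$, and $|W_{l+1}\setminus W_l'|\ge\lambda$ for all $l<T$. Then $\mathbb E\rho(A)\le Ce^{-cT}$.

*Proof.* Group these layers into $\lfloor (T+1)/(r+1)\rfloor$ disjoint *windows* of $r+1$ successive layers. Each of the $r$ steps in a window gives a family $\{X_v\setminus X_u:u\in V_l,\ v\in V_{l+1}\}$. The variables in $W_{l+1}\setminus W_l'$ lie in all members of this family and in no member of another. Call the window *good* if the conclusion of Lemma 4.7 holds for its families.

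Fix the flow, and expand the polynomial of $A$ over the choice of one node in each layer of each good window. A good window multiplies the number of terms by at most $(k-1)^{r+1}$. In each term, it contributes $r$ factors of relative rank at most $1/k$. All other factors have relative rank at most 1.

Hence $\rho(A)\le\prod Z$, where each window contributes $Z=1/2$ if it is good and $Z=1$ otherwise. Each $Z$ has expectation at most $1-\pi/2$, and different windows involve disjoint variables. Lemma 4.4 finishes the proof. ∎

Next we remove the assumption of nesting, at the price of a weaker bound.

**Lemma 4.9.** Let $A$ be a program of inner width at most $w<k$ and length at most $\ell$. Suppose that every edge has gap at most $g$, where $g\ge\lambda$, and that $A$ has gap greater than $g(11T)^w$ for an integer $T\ge1$. Then
$$\mathbb E\rho(A)\le C(\ell+1)^{2w}e^{-cT}.$$

*Proof.* We use induction on $w$. For $w=0$ the hypotheses cannot hold. For $w\ge1$, put $\theta=g(11T)^{w-1}$ and fix an $s$–$t$ path $P$. Write $P(\tau)$ for its node in layer $\tau$.

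Starting from $\tau_0=0$, let $\tau_{j+1}$ be the first layer where the gap from $P(\tau_j)$ along $P$ exceeds $\theta$. This gap is at most $2\theta$. If $\tau_{T'}$ is the last layer obtained, then $11T\theta<(2T'+1)\theta$. So $T'\ge5T\ge3T+2$.

Call a path *tame* if it meets $P$ in every interval of layers $[\tau_j,\tau_{j+1}]$. Any other path has two consecutive visits $a,b$ to $P$ that enclose such an interval. Sort these paths by the first such pair. This gives at most $\ell^2$ classes, each through the subprogram from $a$ to $b$ whose inner nodes avoid $P$. That subprogram has inner width at most $w-1$ and gap greater than $\theta$. By $(*)$ and induction, these classes contribute at most $\ell^2C(\ell+1)^{2w-2}e^{-cT}$.

The tame paths are summed by a program on the layers $\tau_0,\dots,\tau_{T'}$ and the last layer. Between $\tau_j$ and $\tau_{j+1}$, its labels sum only those subpaths that meet $P$. Every node $v$ of this program in layer $\tau_j$, for $0<j<T'$, lies on a tame path. Therefore
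$$X_{P(\tau_{j-1})}\subseteq X_v\subseteq X_{P(\tau_{j+1})}.$$
Lemma 4.8 applies with $V_l$ the layer $\tau_{3l+1}$, with $W_l=X_{P(\tau_{3l})}$ and with $W_l'=X_{P(\tau_{3l+2})}$. The tame paths contribute at most $Ce^{-cT}$, and adding the two bounds proves the claim. ∎

Applying this weak bound to pieces of constant length yields the optimal exponent.

**Lemma 4.10 (Chain Lemma).** For all $\alpha,\beta\ge1$ there are constants $C,c$ with the following property. Let $\theta\ge1$, and let $A$ be a narrow program with gap $N$ and length at most $\alpha N/\theta$. Suppose that the label of every edge of gap $g$ has expected relative rank at most $\beta e^{-g/(\beta\theta)}$. Then $\mathbb E\rho(A)\le Ce^{-cN/\theta}$.

*Proof.* Put $\Gamma=2q(\alpha\ln k+1)$ and $\alpha'=2\beta q\ln(k\beta)$. We claim that the following holds for a sufficiently large constant $\ell$. If $u$ and $v$ are joined by a path of length at most $\ell$ and gap $y\theta$, then
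$$\mathbb E\rho(f_{u\to v})\le\exp\Big(-\Gamma\Big(\frac y\ell-\frac1{2\alpha}\Big)\Big).\tag{1}$$

If $y\le\ell/(2\alpha)$, the right-hand side is at least 1.

If $y\ge\alpha'\ell$, apply Lemma 4.4 to the edges of each of the at most $k^\ell$ paths. The expectation is at most
$$k^\ell\big(\beta^\ell e^{-y/\beta}\big)^{1/q}\le e^{-y/(2\beta q)}.$$
This proves (1) once $\ell\ge2\beta q\Gamma$.

In the remaining range, it suffices to bound the expectation by the constant $e^{-\Gamma\alpha'}$. Put $g=\sqrt\ell\,\theta$, which is at least $\lambda$ for large $\ell$. Sort the paths that use an edge of gap greater than $g$ by the first such edge. By $(*)$, they contribute at most $k^2\ell\beta e^{-\sqrt\ell/\beta}$.

The other paths form a program with edge gaps at most $g$ and total gap greater than $g\sqrt\ell/(2\alpha)$. Lemma 4.9 bounds their contribution by $C(\ell+1)^{2k}e^{-cT}$, where $T=\lfloor\frac1{11}(\sqrt\ell/(2\alpha))^{1/k}\rfloor$. Both contributions tend to 0 as $\ell\to\infty$, uniformly in $A$ and $\theta$. This proves (1).

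Now cut $A$ into $\kappa\le\alpha N/(\theta\ell)+1$ segments of length at most $\ell$, and expand over the at most $k^\kappa$ choices of boundary nodes. In each nonzero term, the segments have disjoint variable sets whose sizes sum to $N$. By (1) and Lemma 4.4,
$$\mathbb E\rho(A)\le k^\kappa\exp\Big(-\frac\Gamma q\Big(\frac N{\theta\ell}-\frac\kappa{2\alpha}\Big)\Big)\le k\,e^{\Gamma/(2\alpha q)}\,e^{-N/(\theta\ell)}.\qquad∎$$

### 4.4 Reducing the Width by Two

**Lemma 4.11.** Let $A$ be a narrow program with affine labels, inner width at most $w$ and gap $N$.

1. If $w\le2$, then $\mathbb E\rho(A)\le Ce^{-cN}$.
2. If $w\ge2$ and $1\le\theta\le N$, then
$$\mathbb E\rho(A)\le Ce^{-cN/\theta}+|A|^4\max_{A'}\mathbb E\rho(A').$$
Here $A'$ ranges over the subprograms of inner width at most $w-2$ and gap at least $\theta$, and an empty maximum is 0.

*Proof.* There are two $s$–$t$ paths $P,P'$ that use different nodes in every layer with at least two nodes. Indeed, every node lies on an $s$–$t$ path, so no node of such a layer separates $s$ from $t$. Apply Menger's theorem between successive one-node layers.

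Put $\varphi(v)=|X_v\setminus X_s|$. Mark each step between adjacent layers at which $\lfloor\varphi/\theta\rfloor$ changes on $P$ or on $P'$. At most $2N/\theta$ steps are marked. Divide $A$ into *segments*, namely the marked steps and the maximal runs of unmarked steps. Contract $A$ to their end layers. The resulting program $\bar A$ has length at most $5N/\theta$.

For part 1, we may assume $N\ge1$ and take $\theta=1$. All nodes lie on $P\cup P'$, so $\varphi$ takes at most two values in an unmarked run. A non-constant label increases $\varphi$. Hence all labels of $\bar A$ are affine, and Lemmas 4.5 and 4.10 apply.

For part 2, call an edge of $\bar A$ *long* if its gap exceeds $5\theta$. The other edges satisfy the hypothesis of Lemma 4.10 with $\beta=5$, since $5/e>1$. So the paths without long edges contribute at most $Ce^{-cN/\theta}$.

Now take a path of $A$ that realizes a long edge $(u,v)$. Cut it into *pieces* at its visits to $P\cup P'$. We claim that some piece has gap greater than $\theta$. This is clear for a marked step. In an unmarked run, the values of $\varphi$ on $P\cup P'$ lie in two intervals of length at most $\theta$. Removing these from $[\varphi(u),\varphi(v)]$ leaves at most three intervals, each crossed by a single piece. If all pieces had gap at most $\theta$, the total gap would be at most $5\theta$. This proves the claim.

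Sort the remaining $s$–$t$ paths by their first long edge $(u,v)$ and by the endpoints $a,b$ of the first piece in it with gap greater than $\theta$. There are at most $|A|^4$ classes. Each is a class through the subprogram from $a$ to $b$ whose inner nodes avoid $P\cup P'$. This subprogram has inner width at most $w-2$, so $(*)$ completes the proof. ∎

### 4.5 Completing the Proof

*Proof of Theorem 4.1.* For the upper bound, Lemma 2.1 gives an ABP of width $2\Delta+1$ and size $2^{O(n^{1/\Delta})}$ for $\operatorname{imm}_{k,2n+1}$. Each of its paths reads one variable from each matrix. Substituting the factors of $H_{k,n}$ for the matrices therefore gives a multilinear ABP.

For the lower bound, we may assume $m\mid n$, by setting $x_i=0$ and $Y_i=I$ for the last few indices. Let $A$ be a multilinear ABP of width $w$ for $H_{k,n}$. It is a narrow program of gap $n$, and $\mathbb E\rho(A)\ge1/k$ by Lemma 4.3. If $w\le2$, this contradicts Lemma 4.11(1) for large $n$.

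Let $w\ge3$, so that $w\le2\Delta+2$. Let $\Phi_j(N)$ be the maximum of $\mathbb E\rho(A')$ over the subprograms $A'$ of $A$ with inner width at most $2j$ and gap at least $N$. For every integer $T\ge1$, Lemma 4.11 gives
$$\Phi_1(T)\le Ce^{-cT},\qquad \Phi_{j+1}(T^{j+1})\le Ce^{-cT}+|A|^4\,\Phi_j(T^j).$$
Thus $\Phi_\Delta(T^\Delta)\le\Delta C|A|^{4(\Delta-1)}e^{-cT}$.

Choose a constant $T_0\ge1$ with $Ce^{-cT_0}\le1/(2k)$. Apply Lemma 4.11(2) to $A$ itself with $\theta=n/T_0$, and put $T=\lfloor\theta^{1/\Delta}\rfloor$. We obtain
$$\frac1k\le\frac1{2k}+\Delta C|A|^{4\Delta}e^{-cT}.$$
Hence $|A|\ge2^{\Omega(n^{1/\Delta})}$. ∎

**Remark 4.12.** The lower bound also holds for approximation in the sense of border complexity. Suppose a multilinear ABP over $\mathbb F(\varepsilon)$ computes $H_{k,n}+\varepsilon G$, where $G$ has coefficients in $\mathbb F[\varepsilon]$. Setting $\varepsilon=0$ cannot increase rank, so Lemma 4.3 holds for this polynomial as well. Without multilinearity, width 2 suffices to approximate formulas in characteristic other than 2 [BIZ18].

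## 5 Consequences for Multilinear Computation

Theorem 4.1 with $k=w+1$ gives the hierarchy.

**Corollary 5.1.** $\mathsf{mlVBP}_w\subsetneq\mathsf{mlVBP}_{w+1}$ for every $w\ge1$.

Call an ABP in the variables of $\operatorname{imm}_{k,n}$ *set-multilinear* if, on every path and for every $i$, at most one label involves $X^{(i)}$. Every monotone ABP for $\operatorname{imm}_{k,n}$ has this property, since it cannot cancel a monomial with two variables from one matrix.

**Corollary 5.2.** For fixed $3\le w<k$, the smallest set-multilinear ABP of width $w$ for $\operatorname{imm}_{k,n}$ has size $2^{\Theta(n^{1/\lfloor(w-1)/2\rfloor})}$.

*Proof.* The upper bound is Lemma 2.1. For the lower bound, substitute the factors of $H_{k,\lfloor(n-1)/2\rfloor}$ for the matrices, and the identity for a leftover matrix. The result is a multilinear ABP. ∎

**Corollary 5.3.** There is a family $(f_N)\in\mathsf{mlVF}$ such that, for every fixed $w$, multilinear ABPs of width $w$ for $f_N$ have size $2^{N^{\Omega(1)}}$. In particular, $\bigcup_w\mathsf{mlVBP}_w\subsetneq\mathsf{mlVF}$.

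*Proof.* Let $n_k=\lfloor N^{1/\log(2k)}\rfloor$ and $f_N=\sum_{2\le k\le\log N}H_{k,n_k}$, with the summands on disjoint variables. Repeated halving gives a multilinear formula for $H_{k,n_k}$ of size
$$O\big((2k)^{\log n_k+3}\big)=O(k^3N).$$
For large $N$, setting all other variables to zero leaves $H_{w+1,n_{w+1}}$, to which Theorem 4.1 applies. ∎

By the simulation in [JMR13], syntactically multilinear *circuits* of constant width are then also strictly weaker than multilinear formulas. In the notation of that paper, $\mathsf{sm\text{-}VsSC}^0\subsetneq\mathsf{sm\text{-}VNC}^1$.

## 6 The Homogeneous Separation

### 6.1 From Bounded Width to Bounded Depth

The next lemma needs no homogeneity. A related decomposition for monotone ABPs of constant degree appears in [KN26].

**Lemma 6.1.** Fix $w,r\ge1$. Let $A$ be an ABP in $n$ variables with width $w$ and formal degree at most $D$. Then its polynomial has a formula of product depth at most $(r+1)w$, formal degree at most $(4D+2)^w$, and size $\operatorname{poly}(n,|A|)\cdot2^{O(D^{1/r})}$.

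*Proof.* We use induction on the inner width. At inner width 0, the polynomial is an affine form.

Otherwise, choose an $s$–$t$ path $P$ with the maximum number of non-constant labels. If $P$ has only constant labels between two of its nodes $a$ and $b$, then by maximality so does every $a$–$b$ path. In that case $f_{a\to b}\in\mathbb F$.

Cut $A$ at both ends of every non-constant edge of $P$. This gives at most $2D+1$ segments. For nodes $u,v$ at opposite ends of a segment, sort the $u$–$v$ paths by their first and last inner node on $P$:
$$f_{u\to v}=f^-_{u\to v}+\sum_{a,b}f^-_{u\to a}\,f_{a\to b}\,f^-_{b\to v}.$$
Here $a$ and $b$ range over the nodes of $P$ strictly inside the segment, with $b$ not before $a$. Each $f^-$ sums the paths whose inner nodes avoid $P$. It has an ABP of smaller inner width and formal degree at most $D$. Each $f_{a\to b}$ is a constant.

The output of $A$ is a product of at most $2D+1$ matrices of dimension at most $w$, with entries $f_{u\to v}$. By Lemma 2.1(3), this product has a formula of product depth $r$ and size $2^{O(D^{1/r})}$ in those entries.

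One level of the induction thus adds $r+1$ to the product depth. It multiplies the size by $|A|^2\,2^{O(D^{1/r})}$ and the formal degree by at most $4D+2$. There are at most $w$ levels. ∎

**Theorem 6.2.** For a family $(f_N)$ in polynomially many variables, the following are equivalent.

1. It has ABPs of polynomial size, bounded width and formal degree $(\log N)^{O(1)}$.
2. It has formulas of polynomial size, bounded depth and formal degree $(\log N)^{O(1)}$.

*Proof.* Lemma 2.1 shows that 2 implies 1. For the converse, apply Lemma 6.1 with a constant $r$ such that $D^{1/r}=O(\log N)$. ∎

We combine this with the lower bound of Limaye, Srinivasan and Tavenas, which Forbes extended to all fields.

**Theorem 6.3 ([LST21, For24]).** For every constant product depth there is a $\gamma>0$ with the following property. If $d\to\infty$ and $d=o(\log n)$, then circuits of that product depth for $\operatorname{imm}_{n,d}$ have size at least $n^{d^\gamma}$ for large $n$.

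**Corollary 6.4.** There is a family in $\mathsf{hVF}$ of degree at most $\log\log N$ that has no ABPs of polynomial size, bounded width and formal degree $(\log N)^{O(1)}$. In particular, $\bigcup_w\mathsf{hVBP}_w\subsetneq\mathsf{hVF}$.

*Proof.* Take $\operatorname{imm}_{n,d}$ with $d=\lfloor\log\log N\rfloor$ and $n=\lfloor N^{1/\log d}\rfloor$. Repeated halving gives a homogeneous formula with at most $(2n)^{\lceil\log d\rceil}=\operatorname{poly}(N)$ leaves. At bounded depth, Theorem 6.3 requires size $N^{\Omega(d^\gamma/\log d)}$, which is superpolynomial. Now apply Theorem 6.2. ∎

### 6.2 Separating Consecutive Widths

Let $\mu=\max(2,\lfloor\log\log N\rfloor)$. We define families indexed by $N$, always placing copies on disjoint variables:

- $G_0$ is a single variable.
- $\Pi_{j+1}$ is the product of $\mu$ copies of $G_j$.
- $G_{j+1}$ is the sum of $N$ copies of $\Pi_{j+1}$.

Both $\Pi_j$ and $G_j$ are homogeneous of degree $\mu^j$.

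**Lemma 6.5.** For every $w$ there is a constant $\delta$ with $G_\delta\notin\mathsf{hVBP}_w$.

*Proof.* Take $\gamma$ from Theorem 6.3 for product depth $2w$. Put $\delta=\lceil2/\gamma\rceil$, $d=\mu^\delta$ and $n=\lfloor N^{1/\mu}\rfloor$. Then $d=o(\log n)$. By Lemma 2.1(3), $\operatorname{imm}_{n,d}$ arises from $G_\delta$ by substituting variables and zeros.

If $G_\delta\in\mathsf{hVBP}_w$, then $\operatorname{imm}_{n,d}$ has ABPs of width $w$, size $\operatorname{poly}(N)$ and formal degree $d=O(\log N)$. Lemma 6.1 with $r=1$ gives formulas of product depth $2w$ and size $\operatorname{poly}(N)$. But Theorem 6.3 requires size at least $n^{\mu^2}=N^{\Omega(\mu)}$. ∎

The next lemma is a counterpart of the Decomposition Lemma of [DR26]. In place of counting monomials, it uses the singular locus argument known from [Kum19]. Let
$$h_{w,d}=\sum_{i=1}^{w+1}\prod_{j=1}^dy_{i,j}$$
be a polynomial in fresh variables. It has a homogeneous ABP of width 3 and size $O(wd)$.

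**Lemma 6.6.** Let $g$ be homogeneous of degree $d\ge2$. Suppose that $g+h_{w,d}$ has a homogeneous ABP $A$ of width $w\ge2$. Then $g$ is a sum of at most $|A|^2$ polynomials with homogeneous ABPs of width $w-1$ and size at most $|A|$.

*Proof.* We claim that every layer contains a node of degree $0$ or $d$. Otherwise, expand along that layer and set the variables of $g$ to zero. This gives
$$h_{w,d}=\sum_{i=1}^wL_iR_i,$$
where no $L_i$ or $R_i$ has a constant term. Over the algebraic closure, these $2w$ polynomials have a common zero set that contains the origin and so has codimension at most $2w$. All first partial derivatives of $h_{w,d}$ vanish on it. But these derivatives vanish only where each of the $w+1$ products has at least two zero variables. That set has codimension $2w+2$, a contradiction.

Sort the $s$–$t$ paths by their last node $a$ of degree 0 and their first node $b$ of degree $d$. The factors $f_{s\to a}$ and $f_{b\to t}$ are constants. The part between $a$ and $b$ uses only inner nodes of degree strictly between $0$ and $d$, so by the claim it has width at most $w-1$. Absorb the constants into its labels and set all $y_{i,j}$ to zero. ∎

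**Theorem 6.7.** $\mathsf{hVBP}_w\subsetneq\mathsf{hVBP}_{w+1}$ for every $w\ge1$.

*Proof.* For $w=1$, the irreducible polynomial $x_1x_2+x_3x_4$ separates the classes. For $w=2$, the polynomial $\sum_{i=1}^8x_iy_i$ has a homogeneous ABP of width 3, but no ABP of width 2 over any field [AW16].

Let $w\ge3$, and assume $\mathsf{hVBP}_{w+1}=\mathsf{hVBP}_w$. We show by induction that every $G_j$ lies in $\mathsf{hVBP}_w$, which contradicts Lemma 6.5. This is clear for $G_0$.

Suppose $G_j\in\mathsf{hVBP}_w$. Then $\Pi_{j+1}\in\mathsf{hVBP}_w$ by Lemma 2.1(1). A sum of two terms costs one unit of width, so
$$\Pi_{j+1}+h_{w,\mu^{j+1}}\in\mathsf{hVBP}_{w+1}=\mathsf{hVBP}_w.$$
By Lemma 6.6, $\Pi_{j+1}$ is a sum of polynomially many homogeneous ABPs of width $w-1$ and polynomial size. The same is then true of $G_{j+1}$. Lemma 2.1(2) now gives $G_{j+1}\in\mathsf{hVBP}_{w+1}=\mathsf{hVBP}_w$. ∎

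For $w\ge3$, the proof shows that one of the finitely many explicit families $G_j$ and $\Pi_j+h_{w,\mu^j}$ with $1\le j\le\delta$ separates the two widths. It does not identify which one, and it gives only a superpolynomial gap.

## References

- [AJS09] V. Arvind, P. S. Joglekar, S. Srinivasan. On lower bounds for constant width arithmetic circuits. ISAAC 2009.
- [AW16] E. Allender, F. Wang. On the power of algebraic branching programs of width two. *Computational Complexity* 25, 2016.
- [BC92] M. Ben-Or, R. Cleve. Computing algebraic formulas using a constant number of registers. *SIAM J. Comput.* 21, 1992.
- [BIZ18] K. Bringmann, C. Ikenmeyer, J. Zuiddam. On algebraic branching programs of small width. *J. ACM* 65, 2018.
- [CLS19] S. Chillara, N. Limaye, S. Srinivasan. Small-depth multilinear formula lower bounds for iterated matrix multiplication with applications. *SIAM J. Comput.* 48, 2019.
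- [DGIJL24] P. Dutta, F. Gesmundo, C. Ikenmeyer, G. Jindal, V. Lysikov. Homogeneous algebraic complexity theory and algebraic formulas. ITCS 2024.
- [DMPY12] Z. Dvir, G. Malod, S. Perifel, A. Yehudayoff. Separating multilinear branching programs and formulas. STOC 2012.
- [DR26] J. Dörfler, A. Rogovskyy. A width hierarchy of monotone algebraic branching programs. arXiv:2611.06608, 2026.
- [Fin92] H. Finner. A generalization of Hölder's inequality and some probability inequalities. *Ann. Probab.* 20, 1992.
- [For24] M. A. Forbes. Low-depth algebraic circuit lower bounds over any field. CCC 2024.
- [JMR13] M. Jansen, M. Mahajan, B. V. R. Rao. Resource trade-offs in syntactically multilinear arithmetic circuits. *Computational Complexity* 22, 2013.
- [KN26] B. Komarath, R. Narayanan. Monotone bounded-width algebraic branching program complexity of coloured graph isomorphism polynomials. arXiv:2612.09744, 2026.
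- [Kum19] M. Kumar. A quadratic lower bound for homogeneous algebraic branching programs. *Computational Complexity* 28, 2019.
- [LO15] J. M. Landsberg, G. Ottaviani. New lower bounds for the border rank of matrix multiplication. *Theory of Computing* 11, 2015.
- [LST21] N. Limaye, S. Srinivasan, S. Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. FOCS 2021.
- [MR08] M. Mahajan, B. V. R. Rao. Arithmetic circuits, syntactic multilinearity, and the limitations of skew formulae. ECCC TR08-048, 2008.
- [NW97] N. Nisan, A. Wigderson. Lower bounds on arithmetic circuits via partial derivatives. *Computational Complexity* 6, 1997.
- [Raz09] R. Raz. Multi-linear formulas for permanent and determinant are of super-polynomial size. *J. ACM* 56, 2009.
- [RR18] C. Ramya, B. V. R. Rao. Lower bounds for special cases of syntactic multilinear ABPs. arXiv:1804.08810, 2018.
- [TLS22] S. Tavenas, N. Limaye, S. Srinivasan. Set-multilinear and non-commutative formula lower bounds for iterated matrix multiplication. STOC 2022.
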